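\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{obs}[thm]{Observation}

\newcommand{\Str}{\mathrm{Str}}
\newcommand{\mv}{\mathrm{mv}}
\newcommand{\Ball}{\mathrm{Ball}}
\newcommand{\Need}{\mathrm{Need}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\E}{\mathbb E}
\newcommand{\ind}{\mathbf 1}

\title{Two-Player Pebble Games and Algebraic Proof Systems:\\
Automating Sum-of-Squares is NP-hard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We connect two-player pebble games with Monomial Calculus, Polynomial Calculus and Sum-of-Squares. From a game with $k$ pebbles and a parameter $d$ we construct in polynomial time a 6-CNF formula. If the first player wins, the formula has refutations of degree $O(k)$ in all three systems, and their size exceeds that of his strategy by only a polynomial factor. If the second player wins, then Sum-of-Squares, and Polynomial Calculus over every field, need degree $d$ and size $2^{\Omega(d)}$.

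The main consequence is that Sum-of-Squares is not automatable unless $\mathrm P=\mathrm{NP}$. It is NP-hard even to distinguish formulas with polynomial size Resolution refutations from formulas that require exponential size in Sum-of-Squares. We also prove, without any assumption, that distinguishing degree $w$ from degree $|F|^{\delta}$ in these systems takes time $|F|^{\Omega(w)}$, and that Sum-of-Squares needs exponentially large coefficients to simulate Resolution.
\end{abst ract}

\section{Introduction}

Pebble games turn questions about computations and proofs into questions about graphs, and they are behind many of the separations and tradeoffs known in proof complexity \cite{Nor13}. For the weaker algebraic proof systems the translation is exact. On pebbling formulas, degree in Nullstellensatz equals the reversible pebbling price \cite{dRMNR21}, and Jaser and Tor\'an \cite{JT26} showed that degree in Monomial Calculus (MC) equals the black pebbling price. They point out that the correspondence stops there, because Polynomial Calculus (PC) refutes every pebbling formula of bounded in-degree in constant degree \cite{BCIP02}. The same happens in Sum-of-Squares (SoS), which simulates PC over the reals \cite{Ber18}.

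A principal reason for studying these stronger systems is that they underlie algorithms. Refutations of degree $w$ in $n$ variables are searched for by linear algebra or semidefinite programming in dimension $n^{O(w)}$. This raises two basic questions. Can a short refutation be found quickly when its degree is high? And can the existence of a degree $w$ refutation be decided in time $n^{o(w)}$?

The first is the question of \emph{automatability} \cite{BPR00}. Atserias and M\"uller \cite{AM20} proved that automating Resolution is NP-hard. Their result was extended to Cutting Planes \cite{GKMP20}, and to Nullstellensatz, PC and Sherali--Adams \cite{dRGNPRS21}. The case of SoS was left open in \cite{dRGNPRS21}, and to our knowledge it has remained open. The obstacle is that the lower bounds in these reductions come from the weak pigeonhole principle, and SoS can count.

For the second question, Berkholz \cite{Ber12} proved that Resolution width is EXPTIME-complete and obtained an unconditional $n^{\Omega(w)}$ time lower bound, using two-player pebble games \cite{KAI79,AIK84}. For SoS it is known that the refutations themselves may need size $n^{\Omega(w)}$ \cite{LN17}. That does not bound the time needed to decide whether they exist.

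We answer both questions negatively, the first one assuming $\mathrm P\ne\mathrm{NP}$. Both answers come from one connection between algebraic proofs and two-player pebble games.

\subsection{Our Results}

In Section~\ref{sec:upper} we associate with a game $\Gamma$ between Spoiler and Duplicator a \emph{strategy formula} $\Str(\Gamma,d)$. It says that Duplicator has a winning strategy, in a slowed version of $\Gamma$, that fits in a table with polynomially many slots. If Spoiler wins, his strategy becomes a refutation in Resolution, MC and SoS (Theorem~\ref{thm:upper}). If Duplicator wins, the formula may still be unsatisfiable because her strategy is too large. Our main technical result is that SoS cannot notice this in degree below $d$ or in size $2^{o(d)}$. The same holds for PC (Theorem~\ref{thm:lower}).

Section~\ref{sec:apps} gives three consequences.
\begin{itemize}
\item Automating SoS is NP-hard (Theorem~\ref{thm:auto}). This holds whether proofs are measured in monomials or in bits.
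\item Distinguishing formulas of degree at most $w$ from formulas of degree above $|F|^\delta$ requires time $|F|^{\Omega(w)}$, in MC, PC and SoS. When $w$ is part of the input, approximating the degree within any fixed polynomial is EXPTIME-hard (Theorem~\ref{thm:time}).
\item SoS with coefficients written in unary does not simulate Resolution (Theorem~\ref{thm:unary}). This was known for Sherali--Adams \cite{GHJ24}.
\end{itemize}

The SoS lower bound does not construct a pseudo-expectation. Given a low degree refutation, we put its squared polynomials in a normal form and show that any sparse table can be extended so that their norm doubles. Since the game is slow, this can be repeated $d^2$ times inside a table of polynomial size. A polynomial of degree $O(d)$ cannot grow so quickly.

Several ingredients come from earlier work. Strategy formulas are a variant of the formulas of \cite{AM20}. The random restriction, and the use of the pigeonhole principle for PC, follow \cite{dRGNPRS21}. Evaluating a multiplicity at an impossible value is an idea from the SoS lower bounds in \cite{Gri01,Pot20}. Forcing repeated growth by adding and merging pointers is due to G\"o\"os et al.\ \cite{GHJ24}. Their argument uses the fact that each term of a Sherali--Adams proof is a nonnegative multiple of a conjunction, which fails for squares. What is new here is the normal form that replaces this property, and its combination with slow games, which turns growth into a degree lower bound.

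\section{Preliminaries}

We write $[n]=\{1,\dots,n\}$ and $(x)_j=x(x-1)\cdots(x-j+1)$. Norms are Euclidean.

\subsection{Pebble Games}

The following game is in the spirit of those in \cite{KAI79}.

\begin{defi}[Two-player pebble game]
A \emph{$k$-pebble game} $\Gamma$ has a finite set $V$ of vertices and a finite set $Q$ of states. Each state is final, or belongs to Spoiler, or belongs to Duplicator. There are maps
\[
\iota:Q\to[k],\qquad \mv:Q\times V\times\{0,1\}\to Q\times V .
\]
A \emph{position} $z=(u;v_1,\dots,v_k)$ consists of a state and the vertices carrying the $k$ pebbles. For $a\in\{0,1\}$, the position $z^a$ is obtained by replacing $(u,v_{\iota(u)})$ with $\mv(u,v_{\iota(u)},a)$.

Play begins in a given position $z_0$. At a non-final position $z$, the owner of its state chooses $a$ and moves to $z^a$. Spoiler wins if a final state is reached, and Duplicator wins otherwise. We put $|\Gamma|=k+|Q|+|V|$.
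\end{defi}

Spoiler \emph{wins with $t$ positions} if there is a list of at most $t$ positions, containing $z_0$, in which each of his positions comes after one of its successors and each position of Duplicator comes after both. He has a winning strategy exactly when this holds for some $t$. The set of positions from which Duplicator wins contains no final position. It contains both successors of each of its Spoiler positions, and at least one successor of each of its Duplicator positions.

\begin{defi}[Slowed game]
The game $\Gamma^H$ has states $(u,h)$ with $u\in Q$ and $0\le h<H$, and starts with clock $h=0$. If $u$ is final, so is every $(u,h)$. Otherwise, for $h<H-1$ the state belongs to Duplicator and both moves just increase $h$. At $h=H-1$ the owner of $u$ makes a move of $\Gamma$, and $h$ returns to $0$.
\end{defi}

The two games have the same winner. If Spoiler wins $\Gamma$ with $t$ positions, he wins $\Gamma^H$ with $tH$ positions.

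\subsection{Formulas and Polynomials}

We write a clause as an implication $X\to Y$, where $X$ is the set of its negated variables and $Y$ the set of its positive variables. For a set $X$ of variables let $m_X=\prod_{x\in X}x$. The clause $C=(X\to Y)$ is encoded by
\[
p(C)=m_X\prod_{y\in Y}(1-y),
\]
which is $1$ on the assignments falsifying $C$ and $0$ on the others. The size of a formula $F$ is denoted $|F|$.

Our lower bounds also allow \emph{twin variables} $\bar x$ standing for $1-x$, so that a monomial is a product of literals. Our upper bounds do not use them.

We need a standard consequence of Markov's inequality for polynomials \cite{EZ64,RC66}.

\begin{lem}\label{lem:markov}
Let $\varphi$ be a univariate polynomial of degree at most $D$ with values in a Euclidean space, where $D\ge1$, and let $M=20D^2$. If $\|\varphi(\lambda)\|\le A$ for all $\lambda\in[M]$, then $\|\varphi(0)-\varphi(1)\|\le A/9$.
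\end{lem}

\begin{proof}
Taking the inner product with a unit vector, we may assume that $\varphi$ is real valued. Let $A'$ be the maximum of $|\varphi|$ on the interval $[0,M]$. Markov's inequality gives $|\varphi'|\le 2D^2A'/M=A'/10$ on this interval. Each of its points is within distance $1$ of $[M]$, so $A'\le A+A'/10$. Hence $|\varphi'|\le A/9$.
\end{proof}

\subsection{Algebraic Proof Systems}

\begin{defi}[PC and MC]
A PC refutation of $F$ over a field \cite{CEI96} derives $1$ by linear combinations and by multiplications with variables. The axioms are the polynomials $p(C)$ for $C\in F$, the polynomials $x^2-x$ and, with twin variables, $x+\bar x-1$. An MC refutation \cite{BG15} may only multiply monomials, and products of a monomial and an axiom. The \emph{degree} is the largest degree of a line. The \emph{size} is the total number of monomials.
\end{defi}

\begin{defi}[SoS]
An SoS refutation of $F$ consists of real polynomials $q_i,h_C$ and numbers $c_i>0$ such that
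\[
-1=\sum_i c_iq_i^2+\sum_{C\in F}h_C\,p(C)
\]
on all Boolean assignments. Its \emph{degree} is the maximum of the numbers $2\deg q_i$ and $\deg h_C+\deg p(C)$. Its \emph{size} is the number of monomials in the $q_i$ and $h_C$. Its \emph{weight} is the sum of the absolute values of the coefficients of the $h_C$.
\end{defi}

This size measure charges nothing for coefficients or for uses of the Boolean axioms, which only strengthens the lower bounds. A proof system is \emph{automatable} if some algorithm finds a refutation of every unsatisfiable $F$ in time polynomial in $|F|$ and the size of the smallest refutation.

We use one known degree lower bound.

\begin{thm}[Razborov \cite{Raz98}]\label{thm:php}
Let $L$ be a finite set. Consider the Boolean axioms for variables $\pi_{\ell,b}$, $\ell\in L$, $b\in[n]$, together with the polynomials
\[
1-\sum_b\pi_{\ell,b},\qquad \pi_{\ell,b}\pi_{\ell',b}\ \ (\ell\ne\ell'),\qquad \pi_{\ell,b}\pi_{\ell,b'}\ \ (b\ne b').
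\]
Over any field, this system has no PC refutation of degree at most $n/2$.
\end{thm}

\section{Monomial Calculus and strategy formulas}\label{sec:upper}

Throughout the paper the following parameters are determined by $d$:
\begin{gather*}
D=6d,\qquad M=20D^2,\qquad R=d^2,\qquad H=R(D+1),\\
m=M(3d+1)(2H+1),\qquad n=(R+3d+1)m,\qquad N=2n .
\end{gather*}
Thus $N=O(d^8)$. We assume that $d$ is at least an absolute constant $d_0$, chosen so that
\begin{equation}\label{eq:d0}
2^R>(2n+1)^{3d}.
\end{equation}

The formula describes a table with \emph{slots} $b\in\{0,\dots,N\}$. An active slot holds a position of $\Gamma^H$ and points to slots holding its successors.

\begin{defi}[Strategy formulas]
Let $Q,V,\iota,\mv,z_0$ refer to $\Gamma^H$. The \emph{variables of slot $b$} are:
\begin{itemize}
\item $g_b$ and $g'_b$; the slot is active if both are true;
\item $y_{b,u}$ for $u\in Q$, and $x_{b,i,v}$ for $i\in[k]$, $v\in V$, which describe a position;
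\item $e_{b,a,c}$ and $r_{b,a,c}$ for $a\in\{0,1\}$, $c\in[N]$, which say that pointer $a$ equals $c$, respectively is at least $c$.
\end{itemize}
For $z=(u;v_1,\dots,v_k)$ let
\[
S(b,z)=\{g_b,\ g'_b,\ y_{b,u},\ x_{b,1,v_1},\dots,x_{b,k,v_k}\}.
\]
The formula $\Str(\Gamma,d)$ has the following clauses, for all values of the indices. In groups 2--6, the variables $g_b,g'_b$ are added to the premise of every clause.
\begin{enumerate}
\item A positive unit clause for each variable in $S(0,z_0)$.
\item $y_{b,u}\to\emptyset$ if $u$ is final; $\ y_{b,u}\to r_{b,a,1}$ for both $a$ if $u$ is Spoiler's; $\ y_{b,u}\to r_{b,0,1}\vee r_{b,1,1}$ if $u$ is Duplicator's.
\item $r_{b,a,c}\to e_{b,a,c}\vee r_{b,a,c+1}$, without the last literal if $c=N$.
\item $e_{b,a,c}\to g_c$ and $e_{b,a,c}\to g'_c$.
\item If $i=\iota(u)$ and $\mv(u,v,a)=(u',v')$, the two clauses
\[
e_{b,a,c}\wedge y_{b,u}\wedge x_{b,i,v}\to y_{c,u'},\qquad
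e_{b,a,c}\wedge y_{b,u}\wedge x_{b,i,v}\to x_{c,i,v'} .
\]
If $i\ne\iota(u)$, the clause $e_{b,a,c}\wedge y_{b,u}\wedge x_{b,i,v}\to x_{c,i,v}$.
\item $y_{b,u}\wedge y_{b,u'}\to\emptyset$ for $u\ne u'$, and $x_{b,i,v}\wedge x_{b,i,v'}\to\emptyset$ for $v\ne v'$.
\end{enumerate}
\end{defi}

This is a 6-CNF, and it can be constructed in time $(|\Gamma|+d)^{O(1)}$.

A \emph{negative refutation} of a formula is a list of sets of variables, ending with $\emptyset$, with the following property. For each listed set $S$ there is a clause $X\to Y$ with $X\subseteq S$ and $|Y|\le2$, such that for every $y\in Y$ some earlier set $S_y$ is contained in $S\cup\{y\}$.

\begin{lem}\label{lem:negative}
Suppose $F$ has a negative refutation with $t$ sets, each of size at most $w$. Then $F$ has a Resolution refutation of width at most $w+2$, an MC refutation of degree at most $w+2$, and an SoS refutation of degree at most $2w+4$. All three have size, and bit size, polynomial in $t+|F|$.
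\end{lem}

\begin{proof}
Consider a listed set $S$ with its clause $C=(X\to Y)$. In Resolution, a subclause of $S\to\emptyset$ follows from $C$ and the clauses derived for the sets $S_y$ in at most two steps.

In MC we derive $m_S$. If some $S_y$ is contained in $S$, we multiply $m_{S_y}$ by the missing variables. Otherwise $Y\cap S=\emptyset$, and we multiply $p(C)$ by variables to get $m_S\prod_{y\in Y}(1-y)$. Apart from $m_S$, each of its monomials is a multiple of some $m_{S_y}$. These can be derived and cancelled.

For SoS, let $J=m_Syy'$ if $Y=\{y,y'\}$ has two elements, and $J=0$ otherwise. Then
\[
\sum_{y\in Y}m_{S_y}-m_S=\sum_{y\in Y}(m_{S_y}-m_Sy)+J-m_{S\setminus X}\,p(C).
\]
On Boolean assignments, $J$ and the differences $m_{S_y}-m_Sy$ take values in $\{0,1\}$, so they equal their own squares. Multiply the identity for $S$ by the number of paths from $\emptyset$ to $S$ in the graph of the refutation, which is at most $2^t$, and sum over $S$. The left sides add up to $-m_\emptyset=-1$.
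\end{proof}

\begin{thm}\label{thm:upper}
If Spoiler wins the $k$-pebble game $\Gamma$ with $t$ positions, then $\Str(\Gamma,d)$ has refutations of Resolution width at most $k+9$, of MC degree at most $k+9$, and of SoS degree at most $2k+18$. Their size is at most $(t+|\Gamma|+d)^{O(1)}$, also in bits.
\end{thm}

\begin{proof}
We give a negative refutation with sets of size at most $k+7$. Following Spoiler's list for $\Gamma^H$, we derive $S(b,z)$ for every slot $b$ and every listed position $z$. If $z$ is final, one clause of group 2 suffices.

Otherwise, let $z^a$ be a successor that comes earlier in the list, and let $c\in[N]$. Start from $S(b,z)\cup\{e_{b,a,c}\}$. Add $g_c$, then $g'_c$, then the state variable of $S(c,z^a)$. Next replace the pebble variables of slot $b$, one at a time, by those of $S(c,z^a)$. Each new variable is the conclusion of a clause of group 4 or 5 whose premise lies in the current set. The last set contains $S(c,z^a)$, which has been derived. Listing the other sets in reverse order therefore derives $S(b,z)\cup\{e_{b,a,c}\}$.

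Group 3 now gives $S(b,z)\cup\{r_{b,a,c}\}$ for $c=N,N-1,\dots,1$. We do this for one move $a$ if $z$ is Spoiler's and for both moves if it is Duplicator's. Group 2 then gives $S(b,z)$. Finally, group 1 removes the variables of $S(0,z_0)$ one by one.

The list has $O(tHN^2k)$ sets, and Lemma~\ref{lem:negative} applies.
\end{proof}

\section{Sum-of-Squares and strategy formulas}\label{sec:lower}

In this section we prove the result for the other player.

\begin{thm}\label{thm:lower}
If Duplicator wins $\Gamma$, then every SoS refutation of $\Str(\Gamma,d)$, and every PC refutation over any field, has degree at least $d$ and size at least $\frac12(4/3)^{d-1}$.
\end{thm}

We first prove a statement about tables that does not depend on their Boolean encoding.

\subsection{Tables}

A \emph{label graph} is a finite set $L$ with a root $\ell_0$ and two successor maps $\sigma_0,\sigma_1:L\to L$. For $A\subseteq L$, let $\Ball_j(A)$ be the set of labels reachable from $A$ in at most $j$ steps. The graph is \emph{slow} if it has no directed cycle of length at most $D$, loops included, and $|\Ball_H(\{\ell\})|\le 2H+1$ for every $\ell$. There is no bound on $|L|$.

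A \emph{table} $\omega$ gives each slot $b\in\{0,\dots,n\}$ a value. The value is either $\bot$, in which case the slot is \emph{empty}, or a triple $(\ell,c_0,c_1)\in L\times[n]^2$. Slot $0$ always has label $\ell_0$. In a triple, the pointer $c_a$ \emph{requires} the label $\sigma_a(\ell)$, and it is \emph{correct} if slot $c_a$ has this label. Tables may have incorrect pointers. We write $\Need(\omega,S)$ for the set of labels required by the incorrect pointers of the slots in $S$, and $\Need(\omega)$ when $S$ consists of all slots.

A \emph{partial table} $\alpha$ gives values to a set of slots, its domain. It is \emph{faulty} if it has an incorrect pointer whose target lies in its domain. Let $\ind_\alpha(\omega)$ be $1$ if $\omega$ extends $\alpha$, and $0$ otherwise. Let $\cF_j$ be the real span of the functions $\ind_\alpha$ whose domain has at most $j$ slots, and let $\cI_j$ be the span of those with $\alpha$ faulty. A product $\ind_\alpha\ind_\beta$ is either $0$ or $\ind_{\alpha\cup\beta}$. Therefore
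\[
\cF_i\cF_j\subseteq\cF_{i+j},\qquad \cF_i\,\cI_j\subseteq\cI_{i+j}.
\]

\begin{prop}\label{prop:main}
For a slow label graph there are no $q_1,\dots,q_s\in\cF_d$ with $1+\sum_iq_i^2\in\cI_{2d}$.
\end{prop}

\subsection{Filling a pool}

Fix a slow label graph. Partition $[n]$ into $R+3d+1$ \emph{pools} of $m$ slots each. Call $U\subseteq L$ \emph{small} if $|U|\le(3d+1)(2H+1)$, so that $M|U|\le m$.

Let $\omega$ be a table in which all slots of the pool $P$ are empty. Let $U$ be small and $\lambda\in[M]$. The random table $\omega[P,U,\lambda]$ is defined as follows.
\begin{itemize}
\item Choose uniformly at random disjoint sets of $\lambda$ slots in $P$, one set for each $\ell\in U$. The slots of that set receive the label $\ell$, and a uniformly random one of them is the \emph{leader} of $\ell$. The rest of $P$ stays empty.
\item A pointer of a newly filled slot goes to the leader of the label it requires, if that label is in $U$. Otherwise it points to its own slot.
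\item Each incorrect pointer of $\omega$ that requires a label in $U$ is redirected to the leader of that label. Nothing else changes outside $P$.
\end{itemize}
This construction makes no sense for $\lambda=0$, since there would be no leaders. Its probabilities, however, can be evaluated there.

\begin{lem}\label{lem:fill}
Let $\alpha$ be a partial table with domain $S$, where $|S|\le D$. There is a polynomial $p_\alpha$ of degree at most $D$ such that
\[
\Pr[\,\omega[P,U,\lambda]\text{ extends }\alpha\,]=p_\alpha(\lambda)\qquad(\lambda\in[M]).
\]
If $U\supseteq\Ball_D(\Need(\omega,S))$, then the following hold.
\begin{enumerate}
\item[(i)] The value $p_\alpha(0)$ is the same for all such $U$. It depends on $\omega$ only through the values of the slots in $S$ and the information of which of their pointers are correct.
\item[(ii)] If $\alpha$ is faulty, then $p_\alpha(0)=0$.
\item[(iii)] If $\Need(\omega,S)=\emptyset$, then $p_\alpha(0)=\ind_\alpha(\omega)$.
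\end{enumerate}
\end{lem}

\begin{proof}
The polynomial is unique because $M>D$. It is zero if $\alpha$ uses in $P$ a label outside $U$, or disagrees with a label or pointer that the construction fixes without a random choice. Otherwise the event is equivalent to the following requirements:
\begin{itemize}
\item every slot in $S\cap P$ is empty or labelled as prescribed by $\alpha$;
\item for every pointer of $\alpha$ that the construction sends to a leader, its target is the leader of the required label.
\end{itemize}
Again $p_\alpha=0$ if these requirements name a leader outside $P$, give a slot two different labels (counting $\bot$), or give a label two leaders.

In the remaining case, let $A\subseteq P$ be the set of slots they mention. Suppose $n_\bot$ of these slots must be empty and $n_\ell$ must have label $\ell$. Call $\ell$ \emph{led} if its leader is prescribed. Counting placements gives
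\begin{equation}\label{eq:prob}
p_\alpha(\lambda)=\frac{(m-\lambda|U|)_{n_\bot}}{(m)_{|A|}}
\prod_{\ell\text{ led}}(\lambda-1)_{n_\ell-1}
\prod_{\ell\text{ not led}}(\lambda)_{n_\ell}.
\end{equation}
Its degree is at most the number of slots of $A$ that are not prescribed leaders. All of these lie in $S$, so the degree is at most $D$.

Now assume $U\supseteq\Ball_D(\Need(\omega,S))$ and $p_\alpha(0)\ne0$. Let $K$ be the set of labels of $\alpha$ on $S\cap P$. By \eqref{eq:prob}, every label in $K$ is led. So it lies in $\Need(\omega,S)$ or has a predecessor in $K$. Follow predecessors inside $K$. Since $|K|\le D$ and there is no cycle of length at most $D$, we reach $\Need(\omega,S)$ within $D-1$ steps. Thus
\[
K\subseteq\Ball_{D-1}(\Need(\omega,S)),
\]
and the successors of all labels in $K$ are in $U$. It follows that every pointer of $\alpha$ is either an unchanged correct pointer of $\omega$ or is prescribed to reach a leader.

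The list of requirements is therefore the same for all admissible $U$, and for all $\omega$ that agree on the data in (i). At $\lambda=0$ the expression \eqref{eq:prob} does not involve $|U|$. So if $p_\alpha(0)$ is nonzero for one choice, it has the same value for every choice. This proves (i).

A correct pointer of $\omega$ ends outside $P$, where labels do not change. A pointer prescribed to reach a leader ends at a slot that is required to have the right label. In both cases, if the target is in $S$ then $\alpha$ gives it the right label. This proves (ii).

Finally let $\Need(\omega,S)=\emptyset$. If $p_\alpha(0)\ne0$, then $K=\emptyset$ and no pointer of $S$ is redirected, so $\omega$ extends $\alpha$. Conversely, if $\omega$ extends $\alpha$, then $A=S\cap P$ and $n_\bot=|A|$, so \eqref{eq:prob} gives $p_\alpha(0)=1$. This proves (iii).
\end{proof}

By the lemma, for $f\in\cF_D$ the expectation $\E f(\omega[P,U,\lambda])$ is a polynomial in $\lambda$ of degree at most $D$. When $U$ is small and contains $\Ball_D(\Need(\omega))$, we denote its value at $0$ by $\Lambda_{\omega,P}(f)$. This value does not depend on $U$. The map $\Lambda_{\omega,P}$ is linear, and
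\begin{equation}\label{eq:design}
\Lambda_{\omega,P}(1)=1,\qquad \Lambda_{\omega,P}(f)=0\quad\text{for }f\in\cI_D .
\end{equation}
It need not be nonnegative on squares.

The next lemma provides the normal form. As a function of $\omega$, the value $\Lambda_{\omega,P}(f)$ has low degree and differs from $f$ only by faulty terms.

\begin{lem}\label{lem:repair}
For every $f\in\cF_d$ and every pool $P$ there is $f^P\in\cF_{3d}$ such that $f^P-f\in\cI_{3d}$, and $f^P(\omega)=\Lambda_{\omega,P}(f)$ whenever the right side is defined.
\end{lem}

\begin{proof}
Write $f$ as a linear combination of indicators and treat each of them separately. So let $f=\ind_\alpha$ with domain $S$, where $|S|\le d$.

Call a partial table $\beta$ \emph{complete} if its domain consists of $S$ and the targets of the pointers that $\beta$ has on $S$. This domain has at most $3d$ slots, and every table extends exactly one complete $\beta$.

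Suppose $\beta$ is extended by some table $\omega$ in which $P$ is empty. The set $U=\Ball_D(\Need(\omega,S))$ is small, because $|\Need(\omega,S)|\le2d$ and $D\le H$. With this $U$ put
\[
c_\beta=p_\alpha(0)-\ind_\alpha(\omega).
\]
By Lemma~\ref{lem:fill}(i), this number depends only on $\beta$. For all other complete $\beta$ put $c_\beta=0$.

If $\beta$ is not faulty, then $\Need(\omega,S)=\emptyset$, and $c_\beta=0$ by Lemma~\ref{lem:fill}(iii). Hence $f^P=f+\sum_\beta c_\beta\ind_\beta$ satisfies $f^P-f\in\cI_{3d}$. If $P$ is empty in $\omega$, then $f^P(\omega)=p_\alpha(0)$. By Lemma~\ref{lem:fill}(i) this equals $\Lambda_{\omega,P}(f)$ when the latter is defined.
\end{proof}

\subsection{Doubling the norm}

Suppose, contrary to Proposition~\ref{prop:main}, that $q_1,\dots,q_s\in\cF_d$ and $1+\sum_iq_i^2\in\cI_{2d}$. For each pool $P$ fix the vector valued function
\[
\Psi_P=(q_1^P,\dots,q_s^P).
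\]
Since $(q_i^P)^2-q_i^2=(q_i^P-q_i)(q_i^P+q_i)\in\cI_{6d}$, we have
\begin{equation}\label{eq:normal}
1+\|\Psi_P\|^2\in\cI_D .
\end{equation}

\begin{lem}\label{lem:double}
Let $P,P'$ be pools, let $P$ be empty in $\omega$, and let $U\supseteq\Ball_D(\Need(\omega))$ be small. For some $\lambda\in[M]$ there is an outcome $\omega'$ of $\omega[P,U,\lambda]$ with
\[
\|\Psi_{P'}(\omega')\|\ \ge\ \max\{3,\ 2\|\Psi_P(\omega)\|\}.
\]
\end{lem}

\begin{proof}
Both
\[
\varphi(\lambda)=\E\,\|\Psi_{P'}(\omega[P,U,\lambda])\|^2
\qquad\text{and}\qquad
\gamma(\lambda)=\E\,\Psi_{P'}(\omega[P,U,\lambda])
\]
are polynomials of degree at most $D$. By \eqref{eq:design} and \eqref{eq:normal}, $\varphi(0)=-1$. By \eqref{eq:design} and Lemma~\ref{lem:repair}, coordinate $i$ of $\gamma(0)$ is
\[
\Lambda_{\omega,P}(q_i^{P'})=\Lambda_{\omega,P}(q_i)=q_i^P(\omega).
\]
Thus $\gamma(0)=\Psi_P(\omega)$.

Let $A=\max_{\lambda\in[M]}\varphi(\lambda)$. For $\lambda\in[M]$ the expectations are genuine, so
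\[
0\le\|\gamma(\lambda)\|^2\le\varphi(\lambda)\le A .
\]
Lemma~\ref{lem:markov} applied to $\varphi$ gives $0\le\varphi(1)\le A/9-1$. Hence $A\ge9$ and $\|\gamma(1)\|\le\sqrt A/3$. Applied to $\gamma$, it gives
\[
\|\Psi_P(\omega)\|=\|\gamma(0)\|\le\frac{\sqrt A}{3}+\frac{\sqrt A}{9}\le\frac{\sqrt A}{2}.
\]
For the $\lambda$ attaining the maximum, some outcome $\omega'$ has $\|\Psi_{P'}(\omega')\|^2\ge A$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Call a table \emph{sparse} if at most $3d$ slots of $[n]$ are nonempty. Let $\Phi$ be the maximum of $\|\Psi_P(\omega)\|$ over all pools $P$ and all sparse tables $\omega$ in which $P$ is empty.

We first claim that for every table $\omega$ in which $P$ is empty, sparse or not,
\begin{equation}\label{eq:growth}
\|\Psi_P(\omega)\|\le(2n+1)^{3d}\,\Phi .
\end{equation}
For $Y\subseteq[n]$, let $\omega_Y$ be obtained from $\omega$ by emptying the slots in $[n]\setminus Y$. The coordinates of $\Psi_P$ lie in $\cF_{3d}$, so $\Psi_P(\omega_Y)$ is a multilinear polynomial of degree at most $3d$ in the characteristic vector of $Y$. The coefficient of the monomial corresponding to a set $Z$, where $|Z|\le3d$, is
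\[
\sum_{Y\subseteq Z}(-1)^{|Z\setminus Y|}\,\Psi_P(\omega_Y).
\]
It has norm at most $2^{|Z|}\Phi$. Summing over $Z$ gives $\|\Psi_P(\omega)\|\le\sum_{j\le3d}\binom nj2^j\Phi$, and \eqref{eq:growth} follows.

Now let $(P_0,\omega_0)$ attain $\Phi$, and let $L_0$ be the set of labels in $\omega_0$. Then $|L_0|\le3d+1$. At most $3d$ pools contain a nonempty slot, so there are distinct pools $P_0,P_1,\dots,P_R$ that are all empty in $\omega_0$.

We construct tables $\omega_1,\dots,\omega_R$ such that $P_i,\dots,P_R$ are empty in $\omega_i$ and all labels of $\omega_i$ lie in $\Ball_{i(D+1)}(L_0)$. Given $\omega_i$ with $i<R$, put
\[
U_i=\Ball_{(i+1)(D+1)}(L_0).
\]
This set contains $\Ball_D(\Need(\omega_i))$. It is small because $(i+1)(D+1)\le H$ and the graph is slow. Apply Lemma~\ref{lem:double} to $\omega_i$ with $P=P_i$, $P'=P_{i+1}$ and $U=U_i$, and let $\omega_{i+1}$ be the resulting table.

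After $R$ steps,
\[
\|\Psi_{P_R}(\omega_R)\|\ge\max\{3,\ 2^R\Phi\}.
\]
Together with \eqref{eq:growth}, this gives $\Phi>0$ and $2^R\le(2n+1)^{3d}$, contradicting \eqref{eq:d0}.
\end{proof}

\subsection{Degree and size lower bounds}

We return to $\Str(\Gamma,d)$ and assume that Duplicator wins.

\paragraph{The restriction.}
To \emph{kill} a slot $b\in[N]$, choose $g_b$ uniformly, set $g'_b=1-g_b$, and give the other variables of the slot uniformly random values. Slots that are not killed are \emph{live}. Kill each slot of $[N]$ independently with probability $1/2$.

A monomial \emph{touches} a slot if it contains one of its literals. Any given literal of a slot in $[N]$ is set to $0$ with probability $1/4$, independently for different slots. So a monomial touching at least $d$ slots survives with probability at most $(3/4)^{d-1}$. With probability at least $1/2$, at least $n$ slots of $[N]$ stay live. We then kill further slots until exactly $n$ remain.

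Suppose a refutation has degree less than $d$ or size less than $\frac12(4/3)^{d-1}$. Then some restriction of this kind leaves $n$ live slots besides slot $0$, and every surviving monomial touches fewer than $d$ slots.

\paragraph{The interpretation.}
Let $L$ be the set of positions of $\Gamma^H$ from which Duplicator wins, with root $z_0$. At a Spoiler position $z\in L$, call both moves \emph{used} and let $\sigma_a(z)=z^a$. At a Duplicator position $z\in L$, fix one used move $a$ with $z^a\in L$, and let $\sigma_0(z)=\sigma_1(z)=z^a$.

This label graph is slow. The clock advances by one modulo $H$ in every step, so every cycle has length at least $H>D$. Also, only one of any $H$ consecutive steps can branch.

Take the live slots as the slots of our tables, and read the variables of a live slot $b$ as functions of its value. If the value is $\bot$, they are all $0$. If it is $(z,c_0,c_1)$, the variables equal to $1$ are those in $S(b,z)$ and, for each used move $a$, the variable $e_{b,a,c_a}$ and the variables $r_{b,a,c}$ with $c\le c_a$.

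The clauses with $g_b,g'_b$ in the premise are satisfied when $b$ is killed. The clauses of groups 1, 2, 3 and 6 hold in every table. A clause of group 4 or 5 with indices $b,a,c$ can fail only if $b$ and $c$ are live, pointer $a$ of $b$ equals $c$, and this pointer is incorrect. Consequently:
\begin{quote}
$(*)$ Every restricted $p(C)$ is a function of at most two slots, and it is nonzero only when the values of these slots form a faulty partial table.
\end{quote}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Assume that a refutation violates one of the two bounds, and restrict it as above.

\emph{Sum-of-Squares.} Absorb $\sqrt{c_i}$ into $q_i$. Under the interpretation, all $q_i$ and $h_C$ belong to $\cF_d$, and $p(C)\in\cI_2$ by $(*)$. Therefore
\[
1+\sum_iq_i^2=-\sum_Ch_C\,p(C)\in\cI_{2d},
\]
contradicting Proposition~\ref{prop:main}.

\emph{Polynomial Calculus.} We use the system of Theorem~\ref{thm:php}, with the labels as pigeons and the $n$ live slots other than $0$ as holes. For a slot $b$ and a value $\nu$ define a polynomial $E_{b,\nu}$ by
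\[
E_{b,\bot}=1-\sum_\ell\pi_{\ell,b},\qquad
E_{b,(\ell,c_0,c_1)}=\pi_{\ell,b}\,\pi_{\sigma_0(\ell),c_0}\,\pi_{\sigma_1(\ell),c_1}.
\]
For $b=0$ only triples with $\ell=z_0$ occur, and the factor $\pi_{\ell,b}$ is omitted. The following polynomials can be derived from the pigeonhole axioms in degree at most $6$:
\begin{itemize}
\item $\sum_\nu E_{b,\nu}-1$, by the axioms $1-\sum_c\pi_{\ell,c}$;
\item $E_{b,\nu}^2-E_{b,\nu}$, and $E_{b,\nu}E_{b,\nu'}$ for $\nu\ne\nu'$;
\item $E_{b,\nu}E_{c,\nu'}$ if $b\ne c$ and the two values form a faulty partial table, and $E_{b,\nu}$ if $\nu$ has a pointer to $b$ itself.
\end{itemize}
For the last item, an incorrect pointer to $c$ that requires $\ell$ contributes the factor $\pi_{\ell,c}$. The value of $c$ contributes either $\pi_{\ell',c}$ with $\ell'\ne\ell$, or $1-\sum_{\ell'}\pi_{\ell',c}$. In both cases the product is derivable.

For a function $f$ of the value of slot $b$, put $[f]_b=\sum_\nu f(\nu)E_{b,\nu}$. Then $[1]_b-1$ and $[f]_b[f']_b-[ff']_b$ are derivable in degree $6$. A monomial $\mu$ is a product of functions $\mu_b$, one for each slot it touches. Define $\mu^*=\prod_b[\mu_b]_b$ and extend this map linearly to polynomials.

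Every line $f$ of the restricted refutation has $\deg f^*\le3d$. For every variable $x$, the difference $(xf)^*-x^*f^*$ is derivable in degree $3d+3$, as one checks monomial by monomial. The translations of the Boolean and twin axioms are derivable in degree $6$. So are those of the clauses: using $[1]_b-1$, the polynomial $p(C)^*$ reduces to $\sum_{\nu,\nu'}p(C)(\nu,\nu')E_{b,\nu}E_{c,\nu'}$, or to the analogous sum for one slot, and by $(*)$ only faulty terms occur.

By induction, the translation of every line is derivable in degree $3d+3\le n/2$. The last line translates to $1$, contradicting Theorem~\ref{thm:php}.
\end{proof}

\section{Pebble Games and Proof Search}\label{sec:apps}

Theorems~\ref{thm:upper} and~\ref{thm:lower} translate hardness results for games into hardness results for proof search.

\subsection{Automatability}

\begin{thm}\label{thm:auto}
There are constants $c,\delta>0$ and a polynomial time map from 3-CNF formulas $G$ to unsatisfiable 6-CNF formulas $F$ with the following properties.
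\begin{enumerate}
\item If $G$ is satisfiable, then $F$ has Resolution, MC and SoS refutations of bit size at most $|F|^c$.
\item If $G$ is unsatisfiable, then every SoS refutation of $F$ has size at least $2^{|F|^\delta}$.
\end{enumerate}
In particular, SoS is not automatable unless $\mathrm P=\mathrm{NP}$.
\end{thm}

\begin{proof}
Add dummy variables so that the number $k$ of variables of $G$ exceeds both the original size of $G$ and a large constant. Let $\Gamma$ have $k$ pebbles and $V=\{0,1\}$. In the first $k$ moves Spoiler places the pebbles, thus choosing an assignment. The game then evaluates $G$ literal by literal. It enters a final state if $G$ is true and loops forever otherwise. Put $F=\Str(\Gamma,k)$, so that $|F|=k^{O(1)}$.

If $G$ is satisfiable, Spoiler wins with $O(k)$ positions, and Theorem~\ref{thm:upper} applies. Otherwise Duplicator wins, and Theorem~\ref{thm:lower} gives size $2^{\Omega(k)}$.

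To see that $F$ is always unsatisfiable, suppose that some assignment satisfies it. Say that slot $b$ holds $z$ if all variables in $S(b,z)$ are true. Slot $0$ holds $z_0$. By groups 2--5, if a Spoiler position is held then both its successors are held, and if a Duplicator position is held then one of its successors is. So all $2^k$ positions at the end of the first phase are held. By group 6 they occupy different slots. This is impossible since $N+1=O(k^8)<2^k$.

Given an automating algorithm, run it on $F$ for the time it is allowed on formulas with a refutation of size $|F|^c$. For large $k$, it finishes exactly when $G$ is satisfiable.
\end{proof}

In the same way, automating SoS in quasi-polynomial or subexponential time would put NP in quasi-polynomial or subexponential time, respectively.

\subsection{The complexity of degree}

The next lemma is the usual simulation of time by alternating space \cite{CKS81}, written as a pebble game.

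\begin{lem}\label{lem:tm}
Fix a deterministic one-tape Turing machine. Let $I$ be an input and let $\beta\ge2$ and $\kappa\ge1$ be such that the machine halts on $I$ using fewer than $\beta^\kappa$ steps and tape cells. One can construct a game with $2\kappa$ pebbles that Spoiler wins exactly when $I$ is accepted. The construction takes time $(|I|+\beta+\kappa)^{O(1)}$, with an exponent independent of the machine.
\end{lem}

\begin{proof}
We may assume that acceptance is recorded permanently in cell $0$, and view the tape as a cycle of length $\beta^\kappa$. The content of a cell, including head and machine state, is a fixed function of the contents of three cells one step earlier.

Let $V=\{0,\dots,\beta-1\}$. The pebbles store the digits of a time $\tau$ and a cell number $j$. The state of the game stores a claimed content for that cell. Initially $\tau=\beta^\kappa-1$, $j=0$, and the claim is acceptance.

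While $\tau>0$, Spoiler names three earlier contents. If they do not produce the claimed content, the game loops forever. Otherwise Duplicator picks one of them as the new claim, and $\tau$ and $j$ are updated digit by digit. When $\tau=0$, the game reads $j$ into its state, identifying all values beyond the input. It enters a final state if the claim agrees with the initial tape, and loops otherwise.

Spoiler can keep a true claim true, and Duplicator can keep a false claim false.
\end{proof}

Call $F$ \emph{$w$-easy} if it has refutations of Resolution width, MC degree and SoS degree at most $w$. Call it \emph{$w$-hard} if it has no refutation of degree at most $w$ in SoS, or in PC over any field.

\begin{thm}\label{thm:time}
\mbox{}
\begin{enumerate}
\item There are $\varepsilon,\delta>0$ such that for every sufficiently large constant $w$, no deterministic Turing machine distinguishes $w$-easy from $|F|^\delta$-hard 6-CNF formulas $F$ in time $O(|F|^{\varepsilon w})$.
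\item For every constant $c\ge1$ it is EXPTIME-hard, given $w$ and an unsatisfiable 6-CNF formula $F$, to distinguish the case that $F$ is $w$-easy from the case that it is $w^c$-hard.
\end{enumerate}
\end{thm}

\begin{proof}
For the first part let $\kappa=\lfloor(w-18)/4\rfloor$. We use the time hierarchy theorem and the quadratic simulation of several tapes by one. They give a language that a one-tape machine decides with fewer than $|I|^\kappa$ steps and cells on all long inputs $I$, but that no multitape machine decides in time $O(|I|^{\kappa/3})$.

Apply Lemma~\ref{lem:tm} with $\beta=|I|$, and let $F=\Str(\Gamma,|I|)$. For long inputs, $F$ is constructed in time $|I|^{c_0}$, where $c_0$ is an absolute constant. If $I$ is accepted, then $F$ is $w$-easy by Theorem~\ref{thm:upper}. Otherwise it is $(|I|-1)$-hard by Theorem~\ref{thm:lower}, and hence $|F|^\delta$-hard for $\delta=1/(c_0+1)$.

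With $\varepsilon=1/(15c_0)$, an algorithm as in the statement would decide the language in time $O(|I|^{c_0}+|I|^{w/15})$. This is $O(|I|^{\kappa/3})$ for large $w$, a contradiction.

For the second part apply Lemma~\ref{lem:tm} to an exponential time machine, with $\beta=2$ and $\kappa=|I|^{O(1)}$. Add $\kappa$ pebbles that Spoiler places freely at the beginning and that are never used again. Put $w=6\kappa+18$ and $d=\lceil w^c\rceil+1$. Theorems~\ref{thm:upper} and~\ref{thm:lower} give the two cases. For large $\kappa$ we have $N+1<2^\kappa$, so the formula is unsatisfiable as in Theorem~\ref{thm:auto}.
\end{proof}

Over a fixed finite field, PC degree $w$ can be decided in time $|F|^{O(w)}$ \cite{CEI96}. So this problem is EXPTIME-complete, and the running time of the Gr\"obner basis algorithm is optimal up to the constant in the exponent.

\begin{obs}
The reversible, black and black-white pebbling prices can be computed in polynomial space. Suppose a polynomial time map sent every unsatisfiable formula to a graph for which one of these prices is polynomially related to the MC, PC or SoS degree of the formula. Then Theorem~\ref{thm:time} would give $\mathrm{PSPACE}=\mathrm{EXPTIME}$. In this sense the characterization of MC degree in \cite{JT26} cannot be extended to all formulas with one-player games.
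\end{obs}

\subsection{Coefficient separations}

The SoS refutations in Lemma~\ref{lem:negative} may have exponentially large coefficients. This cannot be avoided.

\begin{thm}\label{thm:unary}
For every large $d$ there is a formula of size $d^{O(1)}$ that has a Resolution refutation of size $d^{O(1)}$, but all of whose SoS refutations have size or weight $2^{\Omega(d)}$.
\end{thm}

\begin{proof}
Let $\Gamma$ be the game in which Spoiler places $d$ pebbles on $\{0,1\}$, after which play loops forever in a single state. Duplicator wins it. For $v\in\{0,1\}^d$, let $z_v$ be the position of $\Gamma^H$ with that state, clock $0$ and pebbles $v$. Let $F_v$ be $\Str(\Gamma,d)$ together with the clauses $S(b,z_v)\to\emptyset$ for all slots $b$. The proof of Theorem~\ref{thm:upper}, treating $z_v$ as final, gives a Resolution refutation of $F_v$ of polynomial size.

Suppose every $F_v$ has an SoS refutation of size at most $\frac14(4/3)^{d-1}$ and weight at most $W$. Apply the random restriction of Section~\ref{sec:lower}, and call $v$ \emph{good} if all surviving monomials of its refutation touch fewer than $d$ slots. Each $v$ is good with probability at least $3/4$, and there are enough live slots with probability at least $1/2$. So some restriction with $n$ live slots besides $0$ has a set $T$ of at least $2^d/4$ good vectors.

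Under the interpretation, $m_{S(b,z_v)}$ vanishes for killed $b$. For live $b$ it is the indicator $\chi_{b,v}$ that slot $b$ has label $z_v$. Let $\Sigma$ be the cone of sums of squares of functions in $\cF_d$. For $v\in T$ the refutation gives
\[
-1-\sum_bh_{b,v}\,\chi_{b,v}\in\Sigma+\cI_{2d},
\]
where $h_{b,v}$ is the multiplier of the new clause for slot $b$.

The monomials of $h_{b,v}$ are $0/1$-valued, and its coefficients have absolute sum at most $W$. Thus $(W+h_{b,v})\chi_{b,v}$ is a nonnegative combination of $0/1$-valued functions of at most $d$ slots, and it lies in $\Sigma$. Adding these functions gives
\[
-1+W\sum_b\chi_{b,v}\in\Sigma+\cI_{2d}.
\]
Sum this over $v\in T$. For each of the $n+1$ live slots add $W(1-\sum_{v\in T}\chi_{b,v})$, which also lies in $\Sigma$. We obtain
\[
-|T|+W(n+1)\in\Sigma+\cI_{2d}.
\]
By Proposition~\ref{prop:main} this constant cannot be negative. Hence $W\ge 2^d/(4(n+1))=2^{\Omega(d)}$.
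\end{proof}

\section{Conclusions and Open Questions}

On strategy formulas, the winner of a two-player pebble game decides whether the degree is small or large, simultaneously in MC, PC and SoS. A small strategy for Spoiler gives short refutations, and a win for Duplicator forces exponential size. It follows that short SoS refutations cannot be found efficiently unless $\mathrm P=\mathrm{NP}$, and that the $n^{O(w)}$ cost of searching in degree $w$ cannot be improved to $n^{o(w)}$.

We have not optimized the constants $\varepsilon$ and $\delta$, and their best values are open. In particular, we do not know how far the number $O(d^8)$ of slots can be reduced. Our short refutations are in Resolution and MC. It would be interesting to know whether finding SoS refutations remains NP-hard for formulas promised to have short Nullstellensatz refutations. Finally, the lower bound is for static SoS proofs. We do not know whether the doubling argument extends to semialgebraic systems that may multiply derived inequalities.

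\end{document}
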